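\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathbf d}
\newcommand{\e}{\mathfrak e}
\newcommand{\f}{\mathfrak f}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Stability in energy and spacetime convergence]{Stability of the Einstein equations in energy\\ and spacetime convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

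\begin{abstract}
We prove that smooth, spatially closed spin solutions of the Einstein vacuum and Einstein--scalar field equations are stable, on finite time intervals, under perturbations of small energy. The perturbed data have bounded mean curvature and are close only in $H^1\times L^2$, so they may contain many small black holes and have different topology. The estimate is linear in the size of the perturbation and holds as long as a natural foliation exists. No bounds on the perturbed evolution are assumed. If the singularities of the perturbed spacetimes are crushing, we deduce that cosmological times, time separations and coarse null distances converge uniformly outside sets of vanishing volume. This proves a version of a conjecture of Graf and Sormani on FLRW spacetimes. The main tool is a relative form of Witten's energy that is defined on any background.
\end{abstract}

\maketitle

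\section{Introduction}

Do initial data that are close in a weak sense evolve into spacetimes that are close? Cosmology takes a positive answer for granted when it replaces a universe full of stars and black holes by a homogeneous model. Classical Cauchy stability does not justify this step. The local theory of the Einstein equations in $3+1$ dimensions requires two derivatives of the metric in $L^2$ \cite{KRS,ST}, and in that norm a black hole becomes a larger perturbation as its mass decreases.

Stability questions of this kind are a main motivation for the null distance of Sormani and Vega \cite{SV} and for the study of spacetime convergence by Allen and Burtscher \cite{AB}. Graf and Sormani \cite{GS} set the goal of showing that weak convergence of data implies convergence of the developments. They conjectured this for Friedmann--Lema\^itre--Robertson--Walker (FLRW) limits and a suitable matter model; see also Sakovich and Sormani \cite{SS}. In this paper we prove such a theorem, without any symmetry assumption on the limit.

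\subsection{Spacetimes and initial data}

Fix $n\ge3$ and a smooth potential $V\colon\R\to\R$ with $V,V',V''$ bounded. We write $G$ for the Einstein tensor.

\begin{defn}
Let $(M^{n+1},g)$ be a smooth globally hyperbolic spacetime with a closed, connected, spacelike spin Cauchy hypersurface $\Sigma$, and let $\phi\in C^\infty(M)$. We call $(M,g,\phi)$ \emph{admissible} if
\begin{equation}\label{einstein}
 \Box\phi=V'(\phi),\qquad G=d\phi\otimes d\phi-\big(\tfrac12g(d\phi,d\phi)+V(\phi)\big)g+\T,
\end{equation}
where $\T$ satisfies the dominant and strong energy conditions. It is a \emph{background} if $\T=0$.
\end{defn}

Vacuum with any cosmological constant is the case of constant $V$ and $\phi=0$. No matter model is prescribed for $\T$. For $n=3$ every orientable $\Sigma$ is spin.

A spacelike hypersurface has a future unit normal $\nu$, a metric $h$ with connection $D$, a second fundamental form $K=\nabla\nu$ and a mean curvature $H=\tr K$. We put
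\[
 \mathbf u=(h,K,\phi,D\phi,\nu\phi),\qquad \mu=\T(\nu,\nu).
\]
Quantities on the background carry a bar.

\begin{defn}\label{def:d}
Suppose $|H|\le L$ on $\Sigma$. An \emph{$L$-comparison} of $\Sigma$ with $\bar\Sigma$ consists of an open set $U\subseteq\Sigma$, an embedding $U\hookrightarrow\bar\Sigma$ that respects the spin structures and satisfies $L^{-1}\bar h\le h\le L\bar h$, and a function $\chi\in C_c^\infty(U,[0,1])$. Its \emph{discrepancy} $\dd$ is given by
\[
 \dd^2=\int_\Sigma(1-\chi)^2+\int_{\bar\Sigma}(1-\chi)^2+\int_U\Big(|d\chi|^2+\chi^2\big(|\mathbf u-\bar{\mathbf u}|^2+|\bar Dh|^2+\mu\big)\Big).
\]
\end{defn}

If $\chi\equiv1$ and $\mu=0$, this is the distance in $H^1\times L^2$. The cutoff hides a region of small volume and capacity, whose geometry and topology are otherwise arbitrary. For example, cutting off a three-dimensional Schwarzschild neck of mass $m$ between the radii $m$ and $2m$ contributes $O(m)$ to the last integral. Thus only the total mass of the black holes has to be small.

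\subsection{Stability and convergence}

For $\eps>0$, an \emph{$\eps$-slab} is a region $[0,T_1]\times\Sigma$ of $M$, starting at $\Sigma$, on which
\begin{equation}\label{gauge}
 g=-N^2dt^2+h_t,\qquad N=1+\eps H>0 .
\end{equation}
Its leaves $\Sigma_t$ move by a forced mean curvature flow, so they are determined by $\Sigma$ and $\eps$. A comparison identifies $[0,T_1]\times U$ with a subset of the background slab. Our main result is the following estimate.

\begin{thm}\label{thm:energy}
Fix an $\eps$-slab $[0,T_1]\times\bar\Sigma$ in a background, and $L\ge1$. There is a constant $C$ with the following property. Let $[0,T_1']\times\Sigma$, $T_1'\le T_1$, be an $\eps$-slab in any admissible spacetime, and take an $L$-comparison with discrepancy $\dd$. Then
\[
 \int_{\{t\}\times U}\min\big\{1,\ |N-\bar N|^2+|\mathbf u-\bar{\mathbf u}|^2+\mu\big\}\le C\,\dd^2\qquad\text{for all }t\in[0,T_1'].
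\]
\end{thm}

Here norms and measure are those of the background. The constant does not depend on the curvature, injectivity radius, Sobolev constant or topology of the perturbed spacetime. Proposition~\ref{prop:main} is a sharper version, which also controls the connection.

For a statement without a gauge we must exclude that the perturbed development ends early at a naked singularity. Let $\ell$ be the time separation and $\tau=\sup_{p\in\Sigma}\ell(p,\cdot)$ the cosmological time of $J^+(\Sigma)$. We say that $M$ is \emph{censored up to time $T_0$} if for every $c>0$ there is a smooth spacelike Cauchy hypersurface in $I^+(\Sigma)$ at each point of which $\tau\ge T_0$ or $H<-c$. This condition is purely qualitative. It holds if $\tau^{-1}[0,T_0]$ is compact, and it also allows crushing singularities \cite{ES}, such as the one inside a Schwarzschild black hole.

\begin{thm}\label{thm:conv}
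Let $(\bar M,\bar g,\bar\phi)$ be a background with $\bar\tau^{-1}[0,T_0]$ compact. Let $(M_j,g_j,\phi_j)$ be admissible and censored up to time $T_0$, with $L$-comparisons such that $\dd_j\to0$. Fix $T\in(0,T_0)$, and put $X_j=\tau_j^{-1}[0,T]$ and $\bar X=\bar\tau^{-1}[0,T]$. Then there are Borel sets $\Omega_j\subseteq X_j$, identified with subsets of $\bar X$ by diffeomorphisms of open neighborhoods, such that
\begin{enumerate}
\item[(i)] $\vol_{g_j}(X_j\setminus\Omega_j)\to0$ and $\vol_{\bar g}(\bar X\setminus\Omega_j)\to0$;
\item[(ii)] $g_j-\bar g$, $\phi_j-\bar\phi$ and $\tau_j-\bar\tau$ tend to zero uniformly on $\Omega_j$;
\item[(iii)] $\sup_{\Omega_j\times\Omega_j}|\ell_j-\bar\ell|\to0$;
\item[(iv)] $\sup_{\Omega_j\times\Omega_j}|\hat d_{j,k_j}-\hat d_{\bar\tau}|\to0$ for some $k_j\to\infty$.
\end{enumerate}
Here $\hat d_{\bar\tau}$ is the null distance of $\bar X$, and $\hat d_{j,k}$ is the infimum of the $\tau_j$-null length over curves with at most $k$ causal pieces and break points in $\Omega_j$.
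\end{thm}

In (iii), $\ell_j$ is the time separation of all of $M_j$, so curves may pass through the excised region. Thus the strips converge in the Lorentzian Gromov--Hausdorff sense \cite{MSu} once a vanishing volume is removed, and their volumes converge.

\begin{cor}\label{cor:flrw}
Let $\bar g=-dt^2+a(t)^2h_0$ be an FLRW metric with closed spin slices, smooth near $0\le t\le T_0$, whose density and pressure satisfy $\rho+p>0$. Then there is a potential $V$ for which $\bar g$ is the metric of a background, and Theorems~\ref{thm:energy} and~\ref{thm:conv} apply to it.
\end{cor}

\begin{rmrk}
This is a version of the conjecture in \cite{GS}, not its literal form, which uses intrinsic flat convergence for both data and spacetimes. The matter model in Corollary~\ref{cor:flrw} is a scalar field, also when $a(t)$ is the scale factor of a dust universe. For the unrestricted null distances, (iv) gives only an asymptotic upper bound. Our hypotheses allow small handles between distant points, and these are shortcuts for curves that may run backward in time.
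\end{rmrk}

\subsection{Earlier work and the method}

The convergence theorems for the null distance in \cite{AB,PZ} assume control of the metric tensors at all times. The precompactness theorem of Mondino and S\"amann \cite{MS} and the almost splitting theorem of Gigli, Graf, McCann, Ohanyan, Woolgar and Zanardini \cite{GGM} assume a timelike sectional curvature bound. Graf and Sormani \cite{GS} bound volumes of developments in terms of the data. Stability of the Einstein evolution with square-integrable connection is known under torus symmetry; see Le Floch and LeFloch \cite{LL}. We know of no earlier estimate at this regularity around a general background.

Our proof follows the relative entropy strategy of Dafermos \cite{Da} and DiPerna \cite{Di}. The role of the entropy is played by the spinor energy of Witten \cite{W} and Nester \cite{N}. Bray and Finster \cite{BF} used Witten spinors to compare a slice of small mass with flat space, and the idea of removing a small set is familiar from the theorem of Dong and Song \cite{DS}. Parabolic gauges like \eqref{gauge} appear in \cite{RS,FS}.

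A general background has no parallel spinors, and three observations replace them. First, finitely many spinor fields embed the spin frame bundle of the background in a vector space. Spinor fields on $M$ can therefore be used to transfer all background fields to $M$, with an automatic cutoff near black holes. Second, the Hamiltonian constraint bounds multiplication by $K$ in terms of the Dirac operator, and by duality this controls time derivatives. Third, the Einstein equations of the two spacetimes make the divergence of the relative Witten--Nester current quadratic in the error.

\subsection{Outline}

Section~\ref{sec:back} collects background material. In Section~\ref{sec:gauge} we construct the foliation. Section~\ref{sec:energy} contains the proof of Theorem~\ref{thm:energy}. In Section~\ref{sec:conv} we show that most timelike geodesics follow those of the background, and deduce Theorem~\ref{thm:conv} and Corollary~\ref{cor:flrw}.

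\section{Background}\label{sec:back}

We use the signature $(-,+,\dots,+)$ and orthonormal frames $e_0=\nu,e_1,\dots,e_n$. Indices $a,b,c$ run from $0$ to $n$, and $i,l$ from $1$ to $n$. Norms of tensors are Euclidean norms of their frame components.

\subsection{Null distance and time separation}

The null length of a piecewise causal curve with break points $p_0,\dots,p_k$ is $\sum|\tau(p_i)-\tau(p_{i-1})|$. The null distance $\hat d_\tau$ is the infimum of null lengths \cite{SV,AB}.

In a globally hyperbolic spacetime $\ell$ is continuous and realized by geodesics, and the causal relation is closed. In an admissible spacetime $\dv\T=0$ and $|\T|\le C\mu$. Moreover,
\begin{equation}\label{ric}
 \Ric=d\phi\otimes d\phi+\tfrac{2V(\phi)}{n-1}\,g+\T-\tfrac{\tr\T}{n-1}\,g .
\end{equation}
Hence $\Ric(v,v)\ge-\kappa$ for all unit timelike $v$, where $\kappa=\frac2{n-1}\sup|V|$. We use the following standard facts \cite{BEE,McC,TG}. They concern geodesics of length at most $T_0$, and the constants depend only on $n,\kappa,T_0,L$ and the indicated parameter.
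\begin{enumerate}
\item[(C1)] The function $\ell(\cdot,q)$ is locally semiconvex on $I^-(q)$. At each point where it is at least $\alpha>0$, it has a smooth lower support function with unit timelike gradient and with $\Box\ge-C_\alpha$.
\item[(C2)] The complement of the cut locus of $q$ in $I^-(q)$ is open, star-shaped about $q$ and of full measure. On it, $d\vol\le C\,ds\,dv$ in polar coordinates, where $dv$ is the volume of the hyperboloid of unit vectors.
\item[(C3)] Suppose $H\le L$ on $\Sigma$. Almost every $q\in I^+(\Sigma)$ is reached by a unique normal geodesic $\beta_q$ of length $\tau(q)$. Along it, the Jacobian of the normal exponential map satisfies $J(s')\le CJ(s)$ for $s\le s'$.
\end{enumerate}

\subsection{Spinors on a foliated spacetime}

Let $g=-N^2dt^2+h_t$, and let $S$ be the spinor module in dimension $n+1$. Clifford multiplication by $e_a$ is denoted by $\gamma_a$, with $\gamma_0^2=1$ and $\gamma_i^2=-1$. There is a Hermitian inner product $\langle\cdot,\cdot\rangle$ for which $\gamma_0$ is self-adjoint and the $\gamma_i$ are skew-adjoint. The indefinite product $(\varphi,\varphi')=\langle\gamma_0\varphi,\varphi'\rangle$ is $\nabla$-parallel, and all $\gamma_a$ are self-adjoint for it.

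We extend $D$ to the connection obtained from $\nabla$ by projection onto $\R\nu$ and $T\Sigma_t$. It preserves $\nu$ and $\langle\cdot,\cdot\rangle$. We write $D_t=D_{\partial_t}$, while $DZ$ always means the spatial derivative. On spinors,
\begin{equation}\label{conn}
 \nabla_i=D_i+\tfrac12K_{il}\gamma_l\gamma_0,\qquad N\nabla_0=D_t+\tfrac12(D_lN)\gamma_l\gamma_0 .
\end{equation}
On tensors, likewise, $\nabla_i-D_i$ is linear in $K$ and $N\nabla_0-D_t$ is linear in $DN$.

Let $\D=\gamma_iD_i$. It is self-adjoint on $\Sigma_t$ and anticommutes with $\gamma_0$. The Lichnerowicz formula and the Hamiltonian constraint give
\begin{equation}\label{lich}
 \D^2=D^*D+\tfrac14\big(|K|^2-H^2+|d\phi|^2+2V(\phi)+2\mu\big).
\end{equation}
With $k=NK=\frac12\partial_th$, the variation formula of Bourguignon and Gauduchon (see \cite{BGM}) is
\begin{equation}\label{var}
 [D_t,\D]\varphi=-k_{il}\gamma_iD_l\varphi+\tfrac12(D_i\tr k-D_lk_{li})\gamma_i\varphi=k*D\varphi+D*(k\otimes\varphi).
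\end{equation}
The stars denote fixed contractions with constant coefficients. Finally, let $\gamma^{abc}$ be the antisymmetrized product. The identity underlying Witten's argument \cite{W,N} reads, in our conventions,
\begin{equation}\label{RS}
 \gamma^{abc}\nabla_b\nabla_c\varphi=-\tfrac12G^{ab}\gamma_b\varphi .
\end{equation}

\section{The foliation}\label{sec:gauge}

We bound the lapse and show that $\eps$-slabs reach the times required in Theorem~\ref{thm:conv}. By the evolution equation of the mean curvature,
\begin{equation}\label{lapse}
 \partial_tN=\eps(\Delta N-NP),\qquad P=|K|^2+\Ric(\nu,\nu)\ge-\kappa .
\end{equation}
If $|H|\le L$ on $\Sigma$, the maximum principle gives $N\le(1+\eps L)e^{\eps\kappa t}$. Thus $N$ and $|H|$ are uniformly bounded, and the volume forms $dV_t$ of the leaves are uniformly equivalent to $dV_0$. No positive lower bound for $N$ will be used.

\begin{prop}\label{prop:gauge}
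In the situation of Theorem~\ref{thm:conv}, fix $T_1\in(T,T_0)$. If $\eps$ is small enough, then $\bar M$ and all $M_j$ contain $\eps$-slabs over $[0,T_1]$. The cosmological times are less than $T_0$ on these slabs, and $\bar\tau>T$ on $\bar\Sigma_{T_1}$.
\end{prop}

\begin{proof}
Increase $L$ so that $|\bar H|\le L$ on $\bar\Sigma$. Require $\eps L<1$ and $T_1(1+\eps L)e^{\eps\kappa T_1}<T_0$. Move $\Sigma$ with velocity $(1+\eps H)\nu$. This flow exists, and remains smooth and spacelike, as long as it stays in a compact set. This is due to Ecker and Huisken \cite{EH} and, without curvature conditions, to Gerhardt \cite[Sections 3--5]{Ge}. By \eqref{lapse}, $N$ stays positive, so the leaves are Cauchy hypersurfaces which foliate a slab. There $\tau\le t\sup N<T_0$ for $t\le T_1$.

Take the hypersurface provided by censorship for $c=1/\eps$. At a first point of contact its mean curvature would be at least that of the leaf, which exceeds $-1/\eps$, while $\tau<T_0$. So there is no contact, and the flow stays in a compact set until $t=T_1$. The same argument applies to $\bar M$.

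For the last claim, fix $\eta>0$. Mollifying $\bar\tau$ gives a smooth function $w$ on $\bar\tau^{-1}[0,T_0]$ with $|w-\bar\tau|\le\eta$ and $dw(v)\ge1-\eta$ for all future unit vectors $v$. At a minimum of $w$ on a leaf, the leaf touches a level set of $w$ from the future. Hence $\bar H\ge-C_w$ there, with $C_w$ independent of $\eps$. So $\min_{\bar\Sigma_t}w$ grows at a rate of at least $(1-\eta)(1-\eps C_w)$. Choose first $\eta$ and then $\eps$ small.
\end{proof}

\section{The relative energy}\label{sec:energy}

In this section we prove Theorem~\ref{thm:energy}. Constants depend only on the background slab, $\eps$, $V$, $L$ and the background fields that occur. By $\|\cdot\|$ we denote the norm of $L^2(\Sigma_t,dV_t)$.

\subsection{Spinors as coordinates}

Let $A=\D+m\gamma_0$, so that $A^2=\D^2+m^2$. Since $H$ and $V$ are bounded, \eqref{lich} allows us to fix $m$ such that
\begin{equation}\label{coer}
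 \|D\varphi\|^2+\int_{\Sigma_t}\big(1+|K|^2+|d\phi|^2+\mu\big)|\varphi|^2\le4\|A\varphi\|^2 .
\end{equation}
In particular, the self-adjoint elliptic operator $A$ is invertible. We define $\bar A$ with the same $m$.

We regard fields as equivariant functions on the $\mathrm{Spin}(n)$ frame bundle of the leaves. Choose a tuple $\xi=(\xi_1,\dots,\xi_I)$ of spinor fields on $\bar\Sigma$ which embeds the frame bundle of $\bar\Sigma$ onto a submanifold $\mathcal P$ of the unit sphere in $S^I$. To obtain $\xi$, take a tuple that spans every fiber, normalize it, and tensor it with an embedding of $\bar\Sigma$ in a unit sphere, augmented by a constant component. The result determines the base point. It also determines the frame, because $S$ is a faithful representation, and the same holds infinitesimally. Rescale it to unit length, and extend $\xi$ to the slab by $\bar D_t\xi=0$. Then $\mathcal P$ does not depend on $t$.

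Let $\I_0\colon(TU,\bar h_0)\to(TU,h_0)$ be the isometry that is positive and symmetric, lifted to spin frames. Parallel transport by $\bar D_t$ and $D_t$ extends it to isometries $\I_t$. For a smooth background field $Z$ put $Z^\flat=\chi\I Z$, extended by zero. Then $D_tZ^\flat=(\bar D_tZ)^\flat$. On each leaf define
\begin{equation}\label{psi}
 \psi=A^{-1}(\bar A\xi)^\flat .
\end{equation}
This is a smooth tuple of spinor fields on the slab of $M$.

We have no control of the spatial derivatives of $Z^\flat$ for $t>0$, so we need a second way to transfer fields. View $Z$ as a function on $[0,T_1]\times\mathcal P$. Extend it to a smooth equivariant function $\tilde Z$ on $[0,T_1]\times S^I$, using the nearest point projection and a fixed cutoff function of the distance to $\mathcal P$. The \emph{lift} of $Z$ is
\[
 Z^\sharp=\tilde Z(t,\psi).
\]
Lifts are bounded and supported in $\{\frac12\le|\psi|\le2\}$. Lifting commutes with contractions and with Clifford multiplication.

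We measure the difference between the two spacetimes by
\begin{gather*}
 r=|\psi-\xi^\flat|+1-\chi,\qquad u=N-\bar N^\sharp,\qquad \sigma=\tanh(\phi-\bar\phi^\sharp),\qquad b=D\psi-(\bar D\xi)^\sharp,\\
 K'=K-\bar K^\sharp,\qquad \delta=d\phi-(d\bar\phi)^\sharp,\qquad z=DN-(\bar D\bar N)^\sharp,
\end{gather*}
and set
\[
 \e=r+|u|+|\sigma|+|b|+|\psi|\big(|K'|+|\delta|+\sqrt\mu\big),\qquad \f=\e+|D_t\psi|+|\psi||z| .
\]
Note that $\operatorname{dist}(\psi,\mathcal P)\le r$, so $\big||\psi|-1\big|\le r$. As $u$ and $\sigma$ are bounded, it follows that
\begin{equation}\label{weights}
 |\psi|\big(|u|+|\sigma|+\min\{1,r\}\big)\le C\big(r+|u|+|\sigma|\big).
\end{equation}

\begin{lem}\label{lem:lift}
Let $Z$ be a background field, or a tuple of such fields, and $F$ a smooth equivariant map. Then
\begin{enumerate}
\item[(a)] $|Z^\sharp-Z^\flat|+|\psi-\xi^\sharp|\le Cr$ and $|F(Z^\sharp)-F(Z)^\sharp|\le C\min\{1,r\}$;
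\item[(b)] $|DZ^\sharp-(\bar DZ)^\sharp|+|\nabla_iZ^\sharp-(\bar\nabla_iZ)^\sharp|\le C\e$;
\item[(c)] $|D_tZ^\sharp-(\bar D_tZ)^\sharp|\le C|D_t\psi|$ and $N|\nabla_0Z^\sharp-(\bar\nabla_0Z)^\sharp|\le C\f$.
\end{enumerate}
The left-hand sides in (b) and (c) vanish unless $\frac12\le|\psi|\le2$.
\end{lem}

\begin{proof}
A bounded Lipschitz function of $\psi$ that vanishes on $\mathcal P$ is $O(\min\{1,r\})$. Also $|\psi-\I\xi|\le r$ on $U$, and $r\ge1$ outside $U$. This gives (a).

Write $\tilde Z'$ for the derivative of $\tilde Z$ in its second variable. The chain rule gives
\[
 D_iZ^\sharp=\tilde Z'(t,\psi)(\bar D_i\xi)^\sharp+\tilde Z'(t,\psi)b_i,\qquad \bar D_iZ=\tilde Z'(t,\xi)\bar D_i\xi .
\]
By the second identity, $\tilde Z'(t,\psi)(\bar D_i\xi)^\sharp-(\bar D_iZ)^\sharp$ is a function of $(t,\psi)$ that vanishes on $\mathcal P$. This proves the first bound in (b). Since $\bar D_t\xi=0$, we have $D_tZ^\sharp=(\bar D_tZ)^\sharp+\tilde Z'(t,\psi)D_t\psi$, which is the first bound in (c). The other two bounds follow from \eqref{conn} and (a), because $|K'|\le2\e$ and $|z|\le2\f$ where $|\psi|\ge\frac12$.
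\end{proof}

\begin{lem}\label{lem:init}
At $t=0$ we have $\|\e\|\le C\dd$.
\end{lem}

\begin{proof}
Under $\I_0$ the connections of $h$ and $\bar h$ differ by $O(|\bar Dh|)$. Hence
\[
 |D\xi^\flat-(\bar D\xi)^\flat|\le C\big(|d\chi|+\chi|h-\bar h|+\chi|\bar Dh|\big).
\]
So $\varphi=\psi-\xi^\flat$ satisfies $\|A\varphi\|\le C\dd$, and \eqref{coer} bounds $\|r\|$ and $\|b\|$. Since $|\psi|\le|\varphi|+\chi$, we have
\[
 |\psi||K'|\le C|\varphi|(1+|K|)+C\chi|\mathbf u-\bar{\mathbf u}|+Cr,
\]
and \eqref{coer} applies again. The terms with $\delta$ and $\mu$ are treated in the same way. Finally $N-\bar N=\eps(H-\bar H)$, and so $|u|+|\sigma|\le C\chi|\mathbf u-\bar{\mathbf u}|+Cr$.
\end{proof}

\subsection{Time derivatives}

Differentiating \eqref{psi} produces the product $K*b$, which is at best bounded in $L^1$. It is nevertheless under control, since \eqref{coer} contains the weight $|K|^2$.

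\begin{lem}\label{lem:time}
$\|D_t\psi\|\le C\|\e\|$.
\end{lem}

\begin{proof}
By \eqref{var} and $\bar D_t\xi=0$,
\[
 AD_t\psi=\big(\bar k*\bar D\xi+\bar D*(\bar k\otimes\xi)\big)^\flat-k*D\psi-D*(k\otimes\psi).
\]
Lemma~\ref{lem:lift} turns this into
\[
 AD_t\psi=-k*b-D*w+O(\e),\qquad w=k\otimes\psi-(\bar k\otimes\xi)^\sharp=O(\e).
\]
Pair with $\varphi=A^{-1}D_t\psi$ and integrate by parts. By \eqref{coer},
\[
 \|D_t\psi\|^2\le C\|\e\|\big(\||K|\varphi\|+\|D\varphi\|+\|\varphi\|\big)\le C\|\e\|\,\|D_t\psi\|.\qedhere
\]
\end{proof}

The terms of lower order are collected in
\[
 \mathcal L(t)=\int_{\Sigma_t}|\psi-\xi^\flat|^2+(1-\chi)^2+(u^2+\sigma^2)|\psi|^2 ,
\]
which is comparable to $\int(r^2+u^2+\sigma^2)$.

\begin{lem}\label{lem:low}
$\mathcal L'+\eps\int_{\Sigma_t}|\psi|^2|z|^2\le C\|\e\|^2$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:time}, any integrand of size $O(\e^2+|D_t\psi|^2)$ is acceptable. Since $\partial_t\,dV_t=NH\,dV_t$ and $D_t\xi^\flat=0$, this covers the terms in which the derivative falls on $dV_t$, $\psi-\xi^\flat$ or $|\psi|^2$. By Lemma~\ref{lem:lift},
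\[
 \partial_t(\phi-\bar\phi^\sharp)=N\delta(\nu)+O(\e+|D_t\psi|),
\]
where the error vanishes for $|\psi|>2$. So $\sigma|\psi|^2\partial_t\sigma$ is acceptable too.

It remains to consider $2u|\psi|^2\partial_tu$. By \eqref{lapse}, and with an error of the same kind,
\[
 \partial_tu=\eps\dv z-\eps\big(NP-(\bar N\bar P)^\sharp\big)+O(\e+|D_t\psi|).
\]
By \eqref{ric},
\[
 |NP-(\bar N\bar P)^\sharp|\le C\big(|K'|^2+|\delta|^2+\mu\big)+C\big(|K'|+|\delta|+|u|+|\sigma|+\min\{1,r\}\big).
\]
After multiplication by $|u||\psi|^2$ both groups are $O(\e^2)$. For the first we use that $u$ is bounded, and for the second we use \eqref{weights}. Finally $|\psi||Du-z|\le C\e$ and $|u||D\psi|\le C\e$. Therefore
\[
 2\int u|\psi|^2\dv z\le-2\int|\psi|^2|z|^2+C\int|\psi||z|\,\e\le-\int|\psi|^2|z|^2+C\|\e\|^2.\qedhere
\]
\end{proof}

\subsection{The relative Witten--Nester current}

Let $\psi_\pm$, $\xi_\pm$ and $b_\pm$ be the components in the eigenspaces $\gamma_0=\pm1$. For a one-form $\omega$ let $Q(\omega)=\omega\otimes\omega-\frac12g(\omega,\omega)g$. Define
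\[
 \eta^\pm=(\bar\nabla\xi_\pm)^\sharp,\qquad B^\pm=\nabla\psi_\pm-\eta^\pm,\qquad \Theta=\T+Q(\delta),
\]
and the vector field
\[
 \J^a=\sum_\pm\Big(\re\big(B^\pm_b,\gamma^{bac}B^\pm_c\big)+\tfrac12\Theta^{ab}(\psi_\pm,\gamma_b\psi_\pm)\Big).
\]
A sum over the members of the tuple is understood.

\begin{lem}\label{lem:pos}
There is $c>0$ such that $c\,\e^2-C(r^2+u^2+\sigma^2)\le\J^0\le C\e^2$. Moreover, $|B^\pm_i|\le C\e$ and $N|B_0^\pm|\le C\f$.
\end{lem}

\begin{proof}
Since $\gamma^0=-\gamma_0$ and $(\psi_\pm,\gamma_i\psi_\pm)=0$, we have
\[
 \J^0=\sum_\pm\Big(\sum_i|B_i^\pm|^2-\big|\gamma_iB_i^\pm\big|^2\Big)+\tfrac12\big(\mu+\tfrac12|\delta|^2\big)|\psi|^2 .
\]
By \eqref{conn} and Lemma~\ref{lem:lift}(a),
\[
 B_i^\pm=(b_\pm)_i\pm\tfrac12K'_{il}\gamma_l\psi_\pm+O(r),\qquad NB_0^\pm=D_t\psi_\pm\pm\tfrac12z_l\gamma_l\psi_\pm+O(r+|u|).
\]
This gives all the upper bounds. The two main terms of $B_i^\pm$ lie in opposite eigenspaces of $\gamma_0$. Hence
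\[
 \sum_{\pm,i}|B_i^\pm|^2\ge\tfrac12|b|^2+\tfrac18|K'|^2|\psi|^2-Cr^2 .
\]
Next, $\gamma_iB_i^\pm=\big(\D\psi-(\bar\D\xi)^\sharp\big)_\mp\mp\frac12\big(H\psi-(\bar H\xi)^\sharp\big)_\pm$. The first term is $O(r)$ by \eqref{psi}. The second is $O(r+|u|)$, because $H=(N-1)/\eps$ and $\bar H=(\bar N-1)/\eps$.
\end{proof}

\begin{lem}\label{lem:div}
$N|\nabla_a\J^a|\le C\,\e\,\f$.
\end{lem}

\begin{proof}
We treat the two signs separately and omit them from the notation. For each $a$ the form $(B_b,\gamma^{bac}B'_c)$ is Hermitian in $B,B'$. So by \eqref{RS} the first part of $\J$ has divergence
\[
 2\re(B_a,\gamma^{abc}\nabla_bB_c)=-\re\big(B_a,\,G^{ab}\gamma_b\psi+2\gamma^{abc}\nabla_b\eta_c\big).
\]
The second part has divergence $\Theta^{ab}\re(B_a+\eta_a,\gamma_b\psi)+\frac12(\nabla_a\Theta^{ab})(\psi,\gamma_b\psi)$. The sum is
\begin{equation}\label{divJ}
 -\re(B_a,Y^a)+\Theta^{ab}\re(\eta_a,\gamma_b\psi)+\tfrac12(\nabla_a\Theta^{ab})(\psi,\gamma_b\psi),
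\end{equation}
where $Y^a=(G-\Theta)^{ab}\gamma_b\psi+2\gamma^{abc}\nabla_b\eta_c$.

\textit{First term.} Put $p=(d\bar\phi)^\sharp$. By \eqref{einstein}, $G-\Theta=Q(p+\delta)-Q(\delta)-V(\phi)g$. This contains neither $\T$ nor a term quadratic in $\delta$. By Lemma~\ref{lem:lift}(a), \eqref{weights} and the Einstein equation of the background,
\[
 (G-\Theta)^{ab}\gamma_b\psi=(\bar G^{ab}\gamma_b\xi)^\sharp+O(\e).
\]
We subtract the lift of \eqref{RS} for $\xi$ and obtain
\[
 Y^a=2\gamma^{abc}\big(\nabla_b\eta_c-(\bar\nabla_b\bar\nabla_c\xi)^\sharp\big)+O(\e).
\]
Only spatial derivatives occur in $Y^0$. Lemma~\ref{lem:lift} therefore gives $|Y^0|\le C\e$ and $N|Y^i|\le C\f$. Together with Lemma~\ref{lem:pos}, this yields $N|(B_a,Y^a)|\le C\e\f$.

\textit{Second term.} We have $|\Theta|\le C(\mu+|\delta|^2)$, and $\frac12\le|\psi|\le2$ on the support of $\eta$. So this term is $O(\e^2)$.

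\textit{Third term.} Since $\dv\T=0$,
\[
 \nabla^a\Theta_{ab}=\big(V'(\phi)-\nabla^ap_a\big)\delta_b-\delta^a(\nabla_ap_b-\nabla_bp_a).
\]
The Hessian of $\bar\phi$ is symmetric and has trace $V'(\bar\phi)$. By Lemma~\ref{lem:lift} and \eqref{weights}, both brackets are $O(\f)$ after multiplication by $N|\psi|$. As $|\psi||\delta|\le\e$, the proof is complete.
\end{proof}

\subsection{The energy estimate}

\begin{prop}\label{prop:main}
Under the assumptions of Theorem~\ref{thm:energy},
\[
 \sup_{t}\|\e\|^2+\int_0^{T_1'}\|\f\|^2\,dt\le C\dd^2 .
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:pos}, $\mathcal E=\int_{\Sigma_t}\J^0+C_0\mathcal L$ is comparable to $\|\e\|^2$ if $C_0$ is large. The divergence theorem gives $\frac d{dt}\int\J^0=\int N\nabla_a\J^a$. By Lemmas~\ref{lem:time}, \ref{lem:low} and~\ref{lem:div},
\[
 \mathcal E'\le C\|\e\|^2+C\|\e\|\,\||\psi|z\|-C_0\eps\||\psi|z\|^2\le C\mathcal E-\tfrac12C_0\eps\||\psi|z\|^2 .
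\]
Now apply Gr\"onwall's inequality and Lemma~\ref{lem:init}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
For $x\in U$ put $\rho(x)=r(0,x)+|h_0-\bar h_0|(x)+\int_0^{T_1'}\f(t,x)\,dt$. Then $\int_U\rho^2\le C\dd^2$. So we may discard the set where $\rho$ exceeds a small fixed constant.

At the remaining points $r\le\rho\le\frac14$ for all $t$, because $|\partial_tr|\le|D_t\psi|$. Thus $|\psi|\ge\frac34$ and $|\I^{-1}k\I-\bar k|\le C\e$. A $D_t$-parallel vector satisfies $\partial_tv=-kv$, so
\[
 \partial_t\I=-\I\big(\I^{-1}k\I-\bar k\big).
\]
Hence $|\I_t-\mathrm{id}|\le C\rho$ and $|h_t-\bar h_t|\le C\rho$. By Lemma~\ref{lem:lift}(a), the integrand in the theorem is at most $C(\e^2+\rho^2)$.
\end{proof}

\section{Convergence of spacetimes}\label{sec:conv}

We now prove Theorem~\ref{thm:conv}. Convergence of metrics in measure does not by itself control causal curves. We use the estimate for the connection in Proposition~\ref{prop:main}, together with the lower bound on the timelike Ricci curvature.

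Let $W_j$ and $\bar W$ be the slabs of Proposition~\ref{prop:gauge}. They are causally convex. We identify $[0,T_1]\times U_j$ with a subset of $\bar W$, and often drop the index $j$. Replacing $\dd_j$ by a positive upper bound, we assume $\dd_j>0$. Let $d\mathfrak m=dV_t\,dt$, so that $d\vol=N\,d\mathfrak m$.

A property holds for \emph{most} points if it fails on sets whose measure tends to zero. By Theorem~\ref{thm:energy} it does not matter whether we use $\mathfrak m$, $\vol$ or the background volume for this. Most points of $W_j$ and of $\bar W$ lie in $[0,T_1]\times U_j$, and $\f\to0$ in $L^2(\mathfrak m)$.

\subsection{Regular geodesics}

Put $\eta_j=\dd_j^{1/2}$ and $\Gamma_j=\dd_j^{-1/(4n)}$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator of $\bar\Sigma$, and let
\[
 \Sigma_j^*=\big\{x\in U_j:\ r(0,x)\le\eta_j,\ \ \mathcal M\big(|d\chi|+\chi|K-\bar K|\big)(x)\le1\big\}.
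\]
The complement of $\Sigma_j^*$ in $\Sigma_j$ has volume $O(\dd_j)$.

Write the unit tangent of a timelike geodesic as $\Gamma\nu+w$, with $\Gamma=\sqrt{1+|w|^2}$. Its proper time satisfies $ds=(N/\Gamma)\,dt$. A geodesic segment in $W_j$ that starts on $\Sigma_j$ is called \emph{regular} if
\[
 \int_{\{\Gamma\le\Gamma_j\}}\f\,dt\le\eta_j,
\]
and if it starts either in $\Sigma_j^*$ or with $\Gamma>\Gamma_j$.

Every timelike geodesic extends across the whole slab. The geodesic flow preserves the Liouville measure $dv\,d\vol$, which therefore equals $d\lambda\,ds$ for a measure $\lambda$ on the space of these extended geodesics. On any leaf, $d\lambda=\Gamma\,dv\,dV_t=d^nw\,dV_t$. Markov's inequality gives
\begin{equation}\label{irreg}
 \lambda(\text{irregular geodesics})\le C\Gamma_j^n\Big(\eta_j^{-1}\int\f\,d\mathfrak m+\dd_j\Big)\to0 .
\end{equation}

\begin{lem}\label{lem:geo}
Let $\beta_j$ be regular. Suppose that the lengths are bounded away from zero, or that there are points on $\beta_j$ at which $\Gamma$ is bounded and $r\to0$. Then, along a subsequence, there is a timelike geodesic $\beta$ of $\bar W$ such that
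\begin{enumerate}
\item[(a)] $\Gamma$ is uniformly bounded on $\beta_j$;
\item[(b)] the proper times, as functions of $t$, converge uniformly to that of $\beta$;
\item[(c)] $\beta_j(t_j)\to\beta(t)$ whenever $t_j\to t$ and $r(\beta_j(t_j))\to0$.
\end{enumerate}
In the second case $\beta$ is determined by the limit of $(t,\psi,w)$ at the given points.
\end{lem}

\begin{proof}
We have $\int\Gamma\,ds=\int N\,dt\le C$ and $ds\le C\,dt$. So if the lengths are bounded away from zero, $\Gamma$ is bounded on a set of times whose measure is bounded away from zero. Since $r\le\f$, the first case reduces to the second.

Let $y\in S^I$ and $w\in\R^n$ be the components of $\psi$ and $w$ in a $D$-parallel spin frame along $\beta_j$. Then
\[
 \frac{dy}{dt}=D_t\psi+\frac N\Gamma w^iD_i\psi,\qquad \frac{dw}{dt}=-\Gamma\,DN-NKw,\qquad\frac{ds}{dt}=\frac N\Gamma .
\]
Replace $D_t\psi$ by zero, and $N,K,DN,D\psi$ by the lifts of $\bar N,\bar K,\bar D\bar N,\bar D\xi$. This gives a smooth ordinary differential equation for $(y,w,s)$ which is independent of $j$. Its solutions that meet $\{y\in\mathcal P\}$ are the timelike geodesics of $\bar W$ with parallel frames, and they exist on $[0,T_1]$.

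The curve $\beta_j$ solves this equation with an error of at most $C\Gamma\f$, as long as $|y|\ge\frac12$. At the given points, $(t,y,w)$ subconverges to a state with $y\in\mathcal P$. Regularity, Gr\"onwall's inequality and a continuity argument now give uniform convergence of $(y,w,s)$. This proves (a) and (b). For (c), note that $\I\xi$ is a point of $\mathcal P$ which lies over $\beta_j(t_j)$ and is within distance $r$ of $y$.
\end{proof}

\subsection{Time separation on the initial hypersurface}

The next lemma shows that a lower bound for $\ell_j(\cdot,q)$ at one point of $\Sigma_j^*$ spreads to a set of definite volume. The proof is De Giorgi's density argument. Balls and volumes $|\cdot|$ refer to $\bar h_0$.

\begin{lem}\label{lem:dens}
Let $\alpha>0$, $q\in W_j$ and $f=\ell_j(\cdot,q)|_{\Sigma_j}$, with $j$ large. There are constants $C,c,\rho_0>0$, independent of $j$ and $q$, such that
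\begin{enumerate}
\item[(a)] $\|\chi(f-\alpha)_+\|_{W^{1,1}(\bar\Sigma)}\le C$;
\item[(b)] if $x\in\Sigma_j^*$, $f(x)\ge2\alpha$ and $\rho\le\rho_0$, then $\big|\{f>f(x)-\rho\}\cap U_j\cap B_\rho(x)\big|\ge c\rho^n$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider first a smooth function $f$ on spacetime with future unit gradient $\Gamma\nu+Df$, so that $\Gamma=\sqrt{1+|Df|^2}$. Its Hessian annihilates its gradient. Taking the trace over the projection of $T\Sigma$ to $(\nabla f)^\perp$ gives
\[
 \Box f=\Big(h^{il}-\frac{D^if\,D^lf}{\Gamma^2}\Big)\big(D_iD_lf+\Gamma K_{il}\big)\le\Gamma\dv\frac{Df}\Gamma+\sqrt n\,\Gamma|K| .
\]
By (C1), our function $f$ therefore satisfies $\dv(Df/\Gamma)\ge-C(1+|K|)$ almost everywhere on $\{f>\alpha/2\}$. By semiconvexity this holds in the sense of distributions:
\begin{equation}\label{weak}
 \int\frac{\langle Df,D\zeta\rangle}\Gamma\le C\int(1+|K|)\zeta
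\end{equation}
for Lipschitz $\zeta\ge0$ supported in $\{f\ge\alpha\}$. Since $|Df|^2/\Gamma\ge|Df|-1$, the choice $\zeta=\chi(f-\alpha)_+$ proves (a).

For (b), let $\rho\le\alpha$ be small and put
\[
 \varrho=d_{\bar h}(x,\cdot)+(f(x)-f)_+,\qquad E_\rho=\{\varrho<\rho\}\cap U_j,\qquad \theta(\rho)=\rho^{-n}\big|E_\rho\cap\{\chi\ge\tfrac12\}\big| .
\]
The maximal function bound at $x$ has two consequences. First, $\int_{B_\rho(x)}(|d\chi|+\chi|K|)\le C\rho^n$. Second, the mean of $|\chi-\chi(x)|$ over $B_\rho(x)$ is at most $C\rho$. As $\chi(x)\ge\frac34$, this gives $|B_\rho(x)\cap\{\chi<\frac12\}|\le C\rho^{n+1}$.

Take $\zeta=\chi(\rho-\varrho)_+$ in \eqref{weak}. We obtain
\[
 \int_{E_\rho\cap\{f<f(x)\}}\chi|Df|\le C|E_\rho|+C\rho^{n+1},\qquad\text{and so}\qquad\int|d\zeta|\le C\rho^n\big(\theta(\rho)+\rho\big).
\]
On $E_{\rho/2}\cap\{\chi\ge\frac12\}$ we have $\zeta\ge\rho/4$. The Sobolev inequality of $\bar\Sigma$ therefore yields
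\[
 \theta(\rho/2)\le C\big(\theta(\rho)+\rho\big)^{n/(n-1)} .
\]
Hence there is $c_0>0$ such that, once $\theta(\rho)+\rho\le c_0$, each halving of $\rho$ multiplies this quantity by at most $\frac34$. But $\liminf_{\rho\to0}\theta(\rho)>0$, because $f$ is Lipschitz near $x$. So $\theta(\rho)+\rho>c_0$ for all the radii considered, which proves (b).
\end{proof}

\subsection{Time separation in the slab}

\begin{prop}\label{prop:meas}
$\ell_j\to\bar\ell$ in measure on $\bar W\times\bar W$.
\end{prop}

\begin{proof}
Let $\omega_j(q)$ be the $dv$-measure of the directions at $q$ whose geodesics are irregular. By \eqref{irreg}, $\int\omega_j\,d\vol\to0$. So it suffices to consider points $q_j\to q$ with $r(q_j)\to0$ and $\omega_j(q_j)\to0$, and to show that $f_j=\ell_j(\cdot,q_j)$ subconverges in measure to $\bar f=\bar\ell(\cdot,q)$. Since $f_j\le C\,t(q_j)$, we may assume that $q\notin\bar\Sigma$.

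\textit{Step 1: The initial hypersurface.} By Lemma~\ref{lem:dens}(a), the restrictions of $f_j$ subconverge in measure on $\bar\Sigma$ to a function $f_\infty$. Let $x\in\bar\Sigma$ with $\bar f(x)>0$. Regular directions become dense at $q_j$. By Lemma~\ref{lem:geo} there are therefore regular geodesics through $q_j$ which converge to a maximizing geodesic from $x$ to $q$. They start at points $x_j\in\Sigma_j^*$ with $x_j\to x$ and $\liminf f_j(x_j)\ge\bar f(x)$. By Lemma~\ref{lem:dens}(b),
\[
 \big|\{f_\infty\ge\bar f(x)-2\rho\}\cap B_\rho(x)\big|\ge c\rho^n\qquad\text{for all small }\rho .
\]
Taking Lebesgue points $x$, we find that $f_\infty\ge\bar f$ almost everywhere on $\bar\Sigma$.

\textit{Step 2: The possible limit values.} Almost every $p\ll q_j$ is joined to $q_j$ by a unique maximizing geodesic, and $|\nabla f_j|\le\sqrt2\,\Gamma$ at $p$. Let $R_j$ be the set of $p\in W_j$ for which the extension of this geodesic is irregular. By (C2) and $(\Gamma/N)\,ds=dt$,
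\begin{equation}\label{flux}
 \int_{R_j}\Gamma\,d\mathfrak m\le C\omega_j(q_j)\to0 .
\end{equation}
Pass to a subsequence such that $f_j$ generates a Young measure $(\vartheta_p)_{p\in\bar W}$. By \eqref{flux} and Lemma~\ref{lem:geo}, for almost every $p$ the measure $\vartheta_p$ is concentrated on the set consisting of $0$ and the lengths of the timelike geodesics from $p$ to $q$. It remains to show that $\theta(p):=\vartheta_p(\{\bar f(p)\})$ equals $1$ almost everywhere on $I^-(q)$.

\textit{Step 3: Propagation.} Let $\mathcal O$ be the set of points of $I^-(q)\cap\bar W$ outside the cut locus of $q$. It is relatively open, connected and of full measure. It meets $\bar\Sigma$, since maximizing geodesics from $I^-(\bar\Sigma)$ to $q$ cross $\bar\Sigma$.

At a point of $\mathcal O$ the maximizing geodesic is unique and $\exp_q$ is locally invertible. Also, the geodesics in $\bar W$ whose length is at least a given positive number form a compact family. Hence each point of $\mathcal O$ has a connected neighborhood $O$, and numbers $0<\alpha<\alpha'<\inf_O\bar f$, such that every timelike geodesic from $\overline O$ to $q$ of length at least $\alpha$ is maximizing. Choose a smooth function $\zeta$ with $\zeta=0$ on $[0,\alpha]$ and $\zeta=1$ on $[\alpha',\infty)$. Then $\zeta(f_j)$ converges weakly to $\theta$ on $O$. By Step 1 it converges to $1$ in measure on $O\cap\bar\Sigma$.

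Let $Z$ be a smooth vector field with compact support in $O$, which may meet $\bar\Sigma$. We claim that
\begin{equation}\label{nograd}
 \int\big|Z^\sharp(\zeta(f_j))\big|\,d\vol\to0 .
\end{equation}
The contribution of $R_j$ is controlled by \eqref{flux}. Outside $R_j$ the integrand is uniformly bounded, by Lemma~\ref{lem:geo}(a). Suppose it were nonzero at points $p_j\notin R_j$ with $r(p_j)\to0$. Then Lemma~\ref{lem:geo} would give a geodesic from $\overline O$ to $q$ with length in $[\alpha,\alpha']$, which is impossible. So $r$ is bounded away from zero at such points, and their measure tends to zero. This proves \eqref{nograd}.

By Lemma~\ref{lem:lift}, $N\dv_gZ^\sharp-(\bar N\dv_{\bar g}Z)^\sharp\to0$ in $L^2(\mathfrak m)$. Apply the divergence theorem to $\zeta(f_j)Z^\sharp$ and pass to the limit. This gives
\[
 \int_O\theta\,\dv_{\bar g}Z\;d\vol_{\bar g}+\int_{O\cap\bar\Sigma}Z^0\,d\bar V_0=0 .
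\]
Thus $\theta$ is constant on $O$, and the constant is $1$ if $O$ meets $\bar\Sigma$. Since $\mathcal O$ is connected, $\theta=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:conv}}

\textit{Step 1: Cosmological time.} By (C3), every function $F\ge0$ satisfies
\begin{equation}\label{compress}
 \int_{\{0\le\tau_j\le T_0\}}\int_{\beta_q}F\,ds\,d\vol(q)\le C\int F\,d\vol ,
\end{equation}
and the distribution of the starting points of the $\beta_q$ is at most $C\,dV_0$. Take $F=\Gamma_j\f/N$ on $W_j$, and $F=0$ elsewhere. It follows that $\beta_q\cap W_j$ is regular for all $q$ outside a set of vanishing volume. Lemma~\ref{lem:geo} applies to these geodesics, because they start with $\Gamma=1$ and $r\le\eta_j$. Hence $\tau_j\le\bar\tau+o(1)$ at most points of $W_j$. The reverse inequality follows from Proposition~\ref{prop:meas} and $\tau_j(q)\ge\ell_j(p,q)$. So $\tau_j\to\bar\tau$ in measure.

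Next we show that $\vol(X_j\setminus W_j)\to0$. Choose $t_*<T_1$ such that $\bar\tau>T$ for $t\in[t_*,T_1]$. Then $E_j=X_j\cap W_j\cap\{t\ge t_*\}$ has vanishing volume. Suppose that $q\in X_j\setminus W_j$ and that $\beta_q\cap W_j$ is regular. Then $\beta_q$ crosses the whole slab inside $X_j$. By Lemma~\ref{lem:geo}(b), the proper time it spends in $E_j$ has a uniform positive lower bound. Now apply \eqref{compress} to the characteristic function of $E_j$.

\textit{Step 2: Choice of $\Omega_j$.} The level set $\{\bar\tau=T\}$ has measure zero. By Theorem~\ref{thm:energy}, Proposition~\ref{prop:meas} and Step 1, there are sets $\Omega_j'\subseteq X_j\cap\bar X$ which satisfy (i) and (ii), and such that
\[
 \ell_j(p,\cdot)-\bar\ell(p,\cdot)\to0,\qquad \ell_j(\cdot,p)-\bar\ell(\cdot,p)\to0
\]
in measure, uniformly in $p\in\Omega_j'$. Fix $\rho>0$, and let $p_j\to p$ and $q_j\to q$ be sequences in $\Omega_j'\cap\{t\ge\rho\}$.

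Suppose $p\ll q$. For most $x$ near the midpoint of a maximizing geodesic from $p$ to $q$,
\[
 \ell_j(p_j,q_j)\ge\ell_j(p_j,x)+\ell_j(x,q_j)\ge\bar\ell(p,x)+\bar\ell(x,q)-o(1).
\]
Hence $\liminf\ell_j(p_j,q_j)\ge\bar\ell(p,q)$.

Conversely, suppose $p_j\le q_j$ in $M_j$. Take small open sets $O\Subset I^-(p)$ and $O'\Subset I^+(q)$ in $\bar W$. For most $(x,y)\in O\times O'$ we have $x\ll p_j\le q_j\ll y$, and
\[
 \bar\ell(x,y)+o(1)\ge\ell_j(x,y)\ge\bar\ell(x,p)+\ell_j(p_j,q_j)+\bar\ell(q,y)-o(1).
\]
Let $O$ and $O'$ approach $p$ and $q$. We conclude that $p\le q$ and $\limsup\ell_j(p_j,q_j)\le\bar\ell(p,q)$.

By compactness, (iii) holds on $\Omega_j'\cap\{t\ge\rho\}$, and every $g_j$-causal pair in this set is within $o(1)$ of a $\bar g$-causal pair. Both statements persist on $\Omega_j=\Omega_j'\cap\{t\ge\rho_j\}$ if $\rho_j\to0$ slowly enough. This proves (i)--(iii).

\textit{Step 3: Null distance.} Fix $k$. The break points of curves admitted in $\hat d_{j,k}$ subconverge to those of a piecewise causal curve in $\bar X$, and the null lengths converge by (ii). So $\hat d_{j,k}\ge\hat d_{\bar\tau}-o(1)$ uniformly. This remains true for $k=k_j$ if $k_j\to\infty$ slowly enough.

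For the upper bound, note that piecewise timelike curves suffice to compute $\hat d_{\bar\tau}$. Indeed, the break points of a piecewise causal curve can be moved slightly, one after the other, so as to make each piece timelike. Two further short pieces restore the endpoint. Given such a curve, approximate its break points by points of $\Omega_j$. By (iii), consecutive points are chronologically related in $M_j$ for large $j$, and by (ii) the null lengths converge. Since $\bar X$ is compact and $\hat d_{\bar\tau}$ is continuous, (iv) follows.\qed

\subsection{FLRW spacetimes}

\begin{proof}[Proof of Corollary~\ref{cor:flrw}]
Write $\bar G=(\rho+p)\,dt^2+p\,\bar g$. Define the increasing function $\bar\phi(t)$ by $\bar\phi'=\sqrt{\rho+p}$. Set $V(\bar\phi(t))=\frac12(\rho-p)$ near $[0,T_0]$, and extend $V$ to a smooth function of compact support. Then the second equation in \eqref{einstein} holds with $\T=0$. The wave equation follows from the Bianchi identity, because $\bar\phi'\ne0$. Finally $\bar\tau=t$, so $\bar\tau^{-1}[0,T_0]$ is compact.
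\end{proof}

\end{document}
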